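\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cond}{\mathrm{cond}}

\begin{document}
\title{Recurrence of random walks on finite volume homogeneous spaces for groups generated by unipotent elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the conjecture of Eskin and Margulis on recurrence of random walks whose steps have a Zariski closure generated by unipotent elements. For bounded steps, no mass is lost in Ces\`aro mean, and none is lost at all if the walk is centred. For a perfect Zariski closure a first moment is enough.
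\end{abstract}

\noindent Random walks on Lie groups. Lattices. Non-escape of mass. Lyapunov exponents.

\tableofcontents

\section{Introduction}

In 1971 Margulis proved that a unipotent orbit in the space of unimodular lattices never goes to infinity. Dani \cite{Dani} then showed that such an orbit spends most of its time in a compact set, and deduced that the ergodic invariant Radon measures are finite. Eskin and Margulis \cite{EM} looked for the same phenomenon in random walks. Let $G$ be a connected real Lie group, $\Lambda$ a lattice and $X=G/\Lambda$. Let $b_1,b_2,\dots$ be independent elements of $G$ of law $\mu$, set $g_n=b_n\cdots b_1$, and denote by $H$ the Zariski closure of the group generated by $\Ad(\mathrm{supp}\,\mu)$. They proved, under an exponential moment condition, that the laws of $g_nx$ are tight when $\mu$ is Zariski dense in a semisimple group $G$. They conjectured that this persists when $H$ is semisimple, and when $H$ is generated by unipotent elements.

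The semisimple case was proved by Benoist and Quint \cite{BQ}, and B\'enard and de Saxc\'e \cite{BS} lowered the moment condition to a first moment. At the other extreme, when $H$ is unipotent, Breuillard \cite{Br} observed that a drift can make the statement false. Equidistribution theorems for aperiodic unipotent walks were obtained in \cite{Br} and by B\'enard and Breuillard \cite{BB}. Prohaska, Sert and Shi \cite{PSS} treated non-reductive supports which expand the representations of an ambient semisimple group. As far as we know the general case has remained open, even for the Poincar\'e group.

In this work we treat every group generated by unipotent elements, by which we mean that these elements generate a Zariski dense subgroup. We say that $\mu$ is \emph{centred} if $\int\chi(\Ad g)\,d\mu(g)=0$ for every algebraic homomorphism $\chi:H\to(\R,+)$. This holds when $\mu$ is symmetric, and when $H$ is perfect. We prove the two following results.

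\begin{thm}[Recurrence]\label{main}
Suppose that $\mu$ has compact support and that $H$ is generated by unipotent elements. For every compact set $K\subset X$ and every $\delta>0$ there is a compact set $K'\subset X$ such that, for all $x\in K$ and $n\geq1$,
\begin{enumerate}[i)]
\item $\frac1n\sum_{k=0}^{n-1}\Prob(g_kx\in K')\geq1-\delta$;
\item if $\mu$ is centred, $\Prob(g_nx\in K')\geq1-\delta$.
\end{enumerate}
The same inequalities hold for every $x\in\Ad^{-1}(H)K$ and all $n\geq n(x)$.
\end{thm}

\begin{thm}[Perfect groups]\label{perfect}
Suppose that $H$ is perfect and generated by unipotent elements, and only that $\int\log\|\Ad g\|\,d\mu(g)<\infty$. Then the conclusions of Theorem \ref{main} hold. Moreover $K'$ can be chosen so that, for every $x\in\Ad^{-1}(H)K$, almost surely
\[
\liminf_{n\to\infty}\frac1n\#\{k<n:\ g_kx\in K'\}\geq1-\delta .
\]
\end{thm}

Breuillard's example shows that \emph{every} non-centred measure violates $ii)$ on a suitable space (Section \ref{drift}). So for bounded steps the drift is the only obstruction to the conjecture. Theorem \ref{main} also extends Dani's finiteness theorem to the groups for which Shah \cite{Shah} conjectured Ratner's theorems. These groups need not contain any non-trivial unipotent element.

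\begin{cor}\label{finite}
Let $\Gamma$ be a subgroup of $G$ such that the Zariski closure of $\Ad\,\Gamma$ is generated by unipotent elements. Then every $\Gamma$-invariant ergodic Radon measure on $X$ is finite. In particular every closed discrete $\Gamma$-orbit is finite.
\end{cor}

In Section \ref{frame} we attach to the walk a unipotent walk, its \emph{shadow}, and we build a family of norms. In Section \ref{asympt} we show that the walk is recurrent as soon as its shadow is, and we study the shadow. The theorems and the corollary are proved in Section \ref{proofs}.

The method has an analogue in Tardif's study \cite{Tar} of Dudley's processes in the Poincar\'e group. There the process is first corrected by an asymptotic variable which depends on its future. After this correction the growth of a vector is read on the weights of one split element, up to a subexponential remainder, and one coordinate only moves by a summable error. Our argument resembles this scheme at a finite horizon, the correction being the future of the shadow. No statement of \cite{Tar} is needed.

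Several other ideas are borrowed. Our norms are a variant of the height function of \cite{BQ}, and Lemma \ref{norms} $ii)$ replaces their ``mother inequality'', whose formulation uses complete reducibility. The concave thresholds come from \cite{EMM}, the use of an additive drift under a first moment from \cite{BS}, and Proposition \ref{marking} is a martingale version of the marking argument of Kleinbock and Margulis \cite{KM}. Note that \cite{BQ} also allows compact factors in $H$, which our hypothesis excludes.

\section{Homogeneous spaces and the shadow of the walk}\label{frame}

This section sets the framework. We describe the compact subsets of $X$ by norms of vectors, we split the steps of the walk, and we introduce the norms which measure the depth in the cusps.

\subsection{Heights on $G/\Lambda$}

Suppose that $G$ is the identity component of a real algebraic subgroup of $\SL(W)$, where $W$ is a Euclidean space. Let $\mathcal L$ be a countable ordered set with meets and joins, and let $r:\mathcal L\to\{0,\dots,d\}$ be a strictly increasing rank function with
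\[
r(\Delta\wedge\Delta')+r(\Delta\vee\Delta')=r(\Delta)+r(\Delta').
\]
The least and the greatest element have ranks $0$ and $d$ and are called \emph{trivial}.

\begin{defi}
A \emph{height system} on $G/\Lambda$ is a family $(w_\Delta)_{\Delta\in\mathcal L}$ of non-zero vectors of $W$, the two trivial ones being $G$-fixed unit vectors, such that:
\begin{enumerate}[(H1)]
\item $\|gw_{\Delta\wedge\Delta'}\|\,\|gw_{\Delta\vee\Delta'}\|\leq\|gw_\Delta\|\,\|gw_{\Delta'}\|$ for all $g\in G$ and $\Delta,\Delta'\in\mathcal L$;
\item a bounded subset of $W$ contains $w_\Delta$ for only finitely many $\Delta$;
\item $F\subset G$ has relatively compact image in $G/\Lambda$ if and only if $\inf_{g\in F,\,\Delta\in\mathcal L}\|gw_\Delta\|>0$.
\end{enumerate}
\end{defi}

There are two classical examples. For $\SL_d(\R)/\SL_d(\Z)$, take for $W$ the exterior algebra of $\R^d$, for $\mathcal L$ the set of rational subspaces, and for $w_\Delta$ the product of a basis of $\Delta\cap\Z^d$. Then (H1) is the submodularity of covolumes \cite{EMM} and (H3) is Mahler's criterion.

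If $G$ is simple, adjoint and of real rank one, there is a $\Lambda$-invariant locally finite family of disjoint horoballs with cocompact complement \cite{GR}. Take $d=2$, the elements of rank one being these horoballs. Take for $w_\Delta$ a volume element of the Lie algebra of the corresponding horospherical group, in an exterior power of $\mathrm{Lie}(G)$ to which a trivial summand is added. With a suitable normalization $\log\|gw_\Delta\|$ is a fixed positive multiple of the Busemann function of the horoball at the point $g^{-1}o$. Then (H1) says that the horoballs are disjoint.

\begin{lem}\label{reduce}
It suffices to prove Theorems \ref{main} and \ref{perfect} when $X$ carries a height system, with $H$ the Zariski closure in $\SL(W)$ and with $H\cap G$ in place of $\Ad^{-1}(H)$.
\end{lem}

\begin{proof}
The conclusions pass from the target to the source of a proper equivariant map, and in the other direction if the map is onto. They hold on a product when they hold on each factor.

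Let $G'$ be the quotient of $G$ by its largest closed normal amenable subgroup. It is semisimple, with trivial centre and no compact factor. The image $\Lambda'$ of $\Lambda$ is a lattice and $X\to G'/\Lambda'$ is proper; this classical reduction is also the one used in \cite{BQ}. Passing to a subgroup of finite index and to a factor, we may assume that $\Lambda'$ is irreducible. In real rank one we are in the second example. Otherwise the arithmeticity theorem \cite{Mar} gives an adjoint $\mathbb Q$-group $\mathbf L\subset\SL_d$ such that $\mathbf L(\R)^0$ is the product of $G'$ and a compact group, and whose integer points project onto a lattice commensurable with $\Lambda'$. The quotient of $\mathbf L(\R)^0$ by its integer points maps properly onto the quotient of $G'$ by this lattice, and properly into $\SL_d(\R)/\SL_d(\Z)$.

At each step $H$ is replaced by the Zariski closure of its image under an algebraic morphism, which preserves all the hypotheses.
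\end{proof}

From now on we are in this situation, and $\mu$ satisfies the hypotheses of one of the two theorems.

\subsection{The shadow}

The group $H$ is Zariski connected. It is the semi-direct product of a semisimple group $S$ without compact factor and of its unipotent radical. Let $D$ be the smallest normal algebraic subgroup containing $S$. It is the last term of the derived series, and $H/D$ is unipotent.

As an $S$-module, the Lie algebra of the radical is the sum of its fixed vectors and of a subspace of $\mathrm{Lie}(D)$. So there is a connected unipotent subgroup $U$ which commutes with $S$ and satisfies $H=DU$. We choose $U$ minimal. Then $U\cap D$ is contained in the kernel of every homomorphism $U\to\R$, for otherwise this kernel could replace $U$. Hence
\begin{equation}\label{char}
\text{every algebraic homomorphism }U\to\R\text{ extends to }H,\text{ trivially on }D.
\end{equation}
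Using a continuous section of $U\to H/D$, choose $y_i\in U$, a function of $b_i$, with $y_i^{-1}b_i\in D$.

\begin{defi}
The \emph{shadow} of $(g_n)$ is the random walk $u_n=y_n\cdots y_1$ on $U$.
\end{defi}

If $H$ is perfect, then $D=H$ and $u_n=1$. If $\mu$ has compact support the $y_i$ are bounded. We then denote by $U_k$ the set of products of at most $k$ elements of the support of $y_1$ or of their inverses. Since $U$ is unipotent, $\|u\|=O(k^{\dim W})$ on $U_k$. We write $\cond(u)=\|u\|\,\|u^{-1}\|$.

\subsection{A family of norms}

Choose an $\R$-diagonalizable one-parameter subgroup $a^t$ of $S$ which is non-trivial in each simple factor. Let $\pi_\lambda$ be the eigenprojection of $W$ on which it acts by $e^{\lambda t}$. We normalize it so that the positive weights lie in an interval $[1,\lambda_+]$. The group $U$ commutes with $a^t$ and with the $\pi_\lambda$. If $D$ is trivial, all the sums over $\lambda>0$ below are empty.

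Let $\mathcal E$ be the finite-dimensional space of maps $D\to W$ spanned by the maps $h\mapsto Bhw$, with $B\in\mathrm{End}(W)$ and $w\in W$. Endomorphisms of $W$ act on $\mathcal E$ by composition on the left. Fix a compact neighbourhood $\Omega$ of $1$ in the identity component of $D$. It is Zariski dense, so the norm $|\cdot|$ of $L^2(\Omega;W)$, for the normalized Haar measure, is a norm on $\mathcal E$. The subspace
\[
\mathcal M=\{\phi\in\mathcal E:\ \phi(sh)=s\phi(h)\ \text{for all }s\in S,\ h\in D\}
\]
contains the maps $\phi_{u,w}:h\mapsto uhw$, for $u\in U$ and $w\in W$. For $T\geq0$ we set
\[
\|\phi\|_T=|\phi|+\sum_{\lambda>0}e^{\lambda T}|\pi_\lambda\phi| .
\]

The walk and its shadow act together on $\mathcal E$ by $\tau_n\phi(h)=\phi(u_n^{-1}hg_n)$. The operator $\tau_n=\tau(b_n)\cdots\tau(b_1)$ is a product of independent operators with the same law. It preserves $\mathcal M$, commutes with the $\pi_\lambda$, and satisfies
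\begin{equation}\label{tau}
\tau_n\phi_{u,w}=\phi_{uu_n^{-1},\,g_nw}.
\end{equation}
Write $\|\tau\|_*=\max(\|\tau\|,\|\tau^{-1}\|)$ for operators on $\mathcal E$, and set
\[
\ell(b)=\log\big(2\|\tau(b)\|_*^2\big),\qquad L_k=\ell(b_1)+\dots+\ell(b_k).
\]
The variable $\ell(b_1)$ is integrable, and it is bounded when $\mu$ has compact support.

\begin{lem}\label{norms}
There are constants $C_0,C_1\geq1$ such that for all $T\geq0$, $u\in U$, $w\in W$, $z\in G$:
\begin{enumerate}[i)]
\item $C_0^{-1}|a^T\phi|\leq\|\phi\|_T\leq C_0|a^T\phi|$ for $\phi\in\mathcal M$, and
\[
C_0^{-1}\|uw\|\leq\|\phi_{u,w}\|_T\leq C_0e^{\lambda_+T}\|u\|\,\|w\|;
\]
\item if $f(\Delta)$ denotes either $|a^T\phi_{u,zw_\Delta}|$ or $\|\phi_{u,zw_\Delta}\|_T$, then
\[
f(\Delta\wedge\Delta')\,f(\Delta\vee\Delta')\leq C_0\,f(\Delta)\,f(\Delta');
\]
\item if $w$ is not fixed by $D$, then $\|\phi_{1,w}\|_T\to\infty$ as $T\to\infty$;
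\item for $\phi=\phi_{u,w}$ and every $n$,
\[
|\tau_n\phi|\geq|\phi|-C_1\|\tau_n\|_*\,\cond(u)\sum_{\lambda>0}|\pi_\lambda\phi| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
$i)$ The norm $|a^T\phi|$ is comparable to $\sum_\lambda e^{\lambda T}|\pi_\lambda\phi|$, the sum being over all weights. So the first assertion follows if $\sum_{\lambda\geq0}|\pi_\lambda\phi|$ is a norm on $\mathcal M$. If this sum vanishes, the span of $\phi(D)$ is an $S$-module with only negative weights. It is zero, because $a^t$ has determinant one on it. The second assertion follows from $\phi_{u,w}(1)=uw$ and the equivalence of norms on $\mathcal E$.

$ii)$ Since $D$ is Zariski irreducible, two non-zero elements $\phi,\phi'$ of $\mathcal E$ are both non-zero at some point of $\Omega$. By compactness of the unit sphere of $\mathcal E$, the quantity $\sup_{h\in\Omega}\|\phi(h)\|\,\|\phi'(h)\|$ is therefore comparable to $|\phi|\,|\phi'|$. Now apply (H1) to $g=a^Tuhz$, take the supremum over $h\in\Omega$, and use $i)$.

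$iii)$ and $iv)$ Suppose that $\pi_\lambda\phi_{1,w}=0$ for all $\lambda>0$. The $D$-module generated by $w$ then has no positive weight, hence only the weight $0$. So $a^t$ acts trivially on it, hence so does $S$, hence so does $D$. This proves $iii)$. It also shows that we can write $w=w_0+w_1$, with $w_0$ fixed by $D$ and
\[
\|w_1\|\leq C\sum_{\lambda>0}|\pi_\lambda\phi_{1,w}|\leq C\|u^{-1}\|\sum_{\lambda>0}|\pi_\lambda\phi_{u,w}| .
\]
The map $\phi_{u,w_0}$ is constant, so it is fixed by $\tau_n$. Thus
\[
|\tau_n\phi-\phi|\leq2\|\tau_n\|_*|\phi_{u,w_1}|\leq C'\|\tau_n\|_*\|u\|\,\|w_1\|,
\]
which gives $iv)$.
\end{proof}

The following notion depends on a parameter $A>0$, which will be chosen large.

\begin{defi}
Let $T\geq0$ and $0<\theta\leq1$. A pair $(u,z)\in U\times G$ is \emph{$(T,\theta)$-safe} if
\[
\|\phi_{u,zw_\Delta}\|_T\geq\theta\rho_{r(\Delta)}\quad\text{for all }\Delta\in\mathcal L,\qquad\text{where }\rho_r=e^{-Ar(d-r)} .
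\]
We call $T$ the \emph{level}.
\end{defi}

The condition always holds for trivial $\Delta$, and it is preserved when $T$ increases. By Lemma \ref{norms} $i)$ and (H3), bounds on $A$, $T$, $\theta^{-1}$ and $\|u\|$ confine $z\Lambda$ to a compact set when $(u,z)$ is safe.

\section{Asymptotic behavior of the two components}\label{asympt}

We first prove that the components of positive weight grow exponentially (Lemma \ref{expand}) and deduce that the level has a negative drift (Proposition \ref{block}). Next we take for $u$ the future of the shadow. It has only polynomially many values at the relevant precision, and this allows us to compare the walk with its shadow (Proposition \ref{compare}). Finally we study the shadow (Proposition \ref{marking}).

\subsection{The expanding component}

\begin{lem}\label{expand}
There is $\beta>0$ such that, for every weight $\lambda>0$,
\[
\sup_{f\in\pi_\lambda\mathcal M}\Prob\big(|\tau_Nf|<e^{\beta N}|f|\big)\underset{N\to\infty}{\longrightarrow}0 .
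\]
\end{lem}

\begin{proof}
Let $H'\subset H\times U$ be the Zariski closure of the group generated by the support of $(b_1,y_1)$. It is an extension of $H$ by a unipotent group. So it is Zariski connected, with the same reductive quotient as $H$. The last term of its derived series is $D\times\{1\}$, which acts on $\mathcal E$ by right translations. An element $f$ of $\pi_\lambda\mathcal M$ satisfies $f(a^th)=e^{\lambda t}f(h)$, so it is not constant unless it is zero. Hence $\pi_\lambda\mathcal M$ has no non-zero $D$-fixed vector.

Let $\beta_*$ be the minimum of $\int\E\log(|\tau_1f|/|f|)\,d\nu(f)$ over the stationary probabilities $\nu$ on the projective space of $\pi_\lambda\mathcal M$. By the theorem of Furstenberg and Kifer \cite{FK}, there is a non-zero invariant subspace on which $\frac1n\log|\tau_nf|\to\beta_*$ almost surely, for each $f\neq0$. Take an irreducible submodule of it. The unipotent radical acts trivially there and $S$ does not. So the steps generate an unbounded, strongly irreducible group of matrices of determinant one, and $\beta_*>0$ by Furstenberg's theorem \cite{Fur}.

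There is $N_0$ such that $\E\log(|\tau_{N_0}f|/|f|)\geq N_0\beta_*/2$ for all $f\neq0$. Otherwise a limit of Ces\`aro averages would be a stationary probability with integral at most $\beta_*/2$. Now cut the time into blocks of length $N_0$. The increments of $\log|\tau_nf|$ over these blocks have conditional mean at least $N_0\beta_*/2$. They are dominated by independent copies of $L_{N_0}$, uniformly in $f$. Truncating them and using Chebyshev's inequality for martingales, we obtain the lemma for any $\beta<\beta_*/2$. There are finitely many weights.
\end{proof}

\begin{prop}\label{block}
There is $\gamma>0$ with the following property. For every $\delta_0>0$ and every large enough $N$ there are $A_0,T_0$ such that, if $A\geq A_0$, $T\geq T_0+\log\cond(u)$ and $(u,z)$ is $(T,\theta)$-safe, then:
\begin{enumerate}[i)]
\item for every $k\geq1$, the pair $(uu_k^{-1},g_kz)$ is $(T+L_k,\theta)$-safe;
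\item with probability at least $1-\delta_0$, the pair $(uu_N^{-1},g_Nz)$ is $(T-\gamma N,\theta)$-safe.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\gamma=\beta/(2\lambda_+)$, fix $M>\E\,\ell(b_1)$, and set $T_0=\log C_1+(M+\gamma)N$. Write $\phi_\Delta=\phi_{u,zw_\Delta}$. By \eqref{tau} we have to bound the norms of the $\tau_k\phi_\Delta$ from below. Since the positive weights are at least $1$, Lemma \ref{norms} $iv)$ gives the following implication, for $s>0$ and $\phi=\phi_\Delta$:
\begin{equation}\label{step}
\left.\begin{array}{r}
e^{\lambda T'}|\pi_\lambda\tau_k\phi|\geq(1+s)e^{\lambda T}|\pi_\lambda\phi|\ \text{ for all }\lambda>0\\[2pt]
se^T\geq C_1\|\tau_k\|_*\,\cond(u)
\end{array}\right\}\ \Longrightarrow\ \|\tau_k\phi\|_{T'}\geq\|\phi\|_T .
\end{equation}
Since $e^{L_k}\geq2\|\tau_k\|_*^2$, we may take $s=\|\tau_k\|_*$ and $T'=T+L_k$. This proves $i)$.

For $ii)$, set $B=e^{(M+\lambda_+\gamma)N}$ and call $\Delta$ \emph{critical} if $\|\phi_\Delta\|_T<B\theta\rho_{r(\Delta)}$. Suppose that two distinct critical elements have the same rank $r$. Their meet and join have ranks $r-j$ and $r+j$ with $j\geq1$. Safety and Lemma \ref{norms} $ii)$ give
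\[
\theta^2\rho_{r-j}\rho_{r+j}\leq C_0B^2\theta^2\rho_r^2,\qquad\text{that is}\qquad e^{2Aj^2}\leq C_0B^2 .
\]
Choose $A_0$ so that $e^{2A_0}>C_0B^2$. There are then at most $d+1$ critical elements.

Take $N$ large, with $e^{\beta N/2}\geq2$. By the law of large numbers and Lemma \ref{expand}, with probability at least $1-\delta_0$ we have $\|\tau_N\|_*\leq e^{MN}$ and
\[
|\pi_\lambda\tau_N\phi_\Delta|\geq e^{\beta N}|\pi_\lambda\phi_\Delta|\qquad\text{for all critical }\Delta\text{ and all }\lambda>0 .
\]
On this event, \eqref{step} applies to the critical elements with $s=1$ and $T'=T-\gamma N$. For the other elements we simply have
\[
\|\tau_N\phi_\Delta\|_{T-\gamma N}\geq B^{-1}\|\phi_\Delta\|_T\geq\theta\rho_{r(\Delta)} .\qedhere
\]
\end{proof}

\subsection{Comparison with the shadow}

In the rest of Section \ref{asympt}, $\mu$ has compact support. We set $\eta=\gamma/4$.

\begin{prop}\label{compare}
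There is $A_0$ such that, for all $A\geq A_0$ and $\delta>0$, there is a compact set $K'\subset X$ satisfying, for all $z\in G$ and $n\geq0$,
\[
\Prob\big((u_n,z)\text{ is }(\eta n/2,1)\text{-safe and }g_nz\Lambda\notin K'\big)\leq\delta .
\]
\end{prop}

\begin{proof}
Let $\bar\ell$ be a bound for $\ell(b_1)$. Fix $\delta_0\leq1/8$ with $6\delta_0\bar\ell\leq\eta/4$, then $N$, $A_0$ and $T_0$ as in Proposition \ref{block}. We first halve the level for a deterministic $u$.

\begin{lem}\label{stage}
There are $c>0$ and $m_*$ such that the following holds for $m\geq m_*$, $m\leq k\leq3m$, $u\in U_{4m}$ and $A\geq A_0$. If $(u,z)$ is $(2\eta m,\theta)$-safe, then $(uu_k^{-1},g_kz)$ is $(\eta m,\theta)$-safe with probability at least $1-e^{-cm}$.
\end{lem}

\begin{proof}[Proof of the lemma]
The elements $uu_i^{-1}$, $i\leq k$, lie in $U_{7m}$, so $\log\cond(uu_i^{-1})=O(\log m)$. For large $m$, Proposition \ref{block} thus applies at every level $T\geq\eta m/2$.

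Cut the time into $I=\lfloor k/N\rfloor$ blocks of length $N$ and start at level $2\eta m$. Call a block \emph{good} if the event of Proposition \ref{block} $ii)$ occurs for the current pair and level $T$. In that case replace $T$ by $\max(T-\gamma N,\eta m/2)$, and otherwise by $T+\bar\ell N$. The current pair is always safe at the current level.

Given the past, a block is bad with probability at most $\delta_0$. By Azuma's inequality there are at most $2\delta_0I$ bad blocks, outside an event of probability $e^{-cm}$. Together they raise the level by at most $6\delta_0\bar\ell m\leq\eta m/4$. If the floor $\eta m/2$ were never reached, the good blocks would lower the level by at least $\frac34\gamma(m-N)=3\eta(m-N)$, which is impossible for large $m$. So the floor is reached and the last level is at most $3\eta m/4$. The remaining steps add at most $\bar\ell N\leq\eta m/4$.
\end{proof}

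We come back to the proposition. If $v\in U$ and $\|v-1\|\leq\eps$, then $\|\phi_{vu,w}\|_T\geq(1-\eps)\|\phi_{u,w}\|_T$, because $v$ commutes with the $\pi_\lambda$. For each $m$ choose a set $\mathcal N_m\subset U_{4m}$ such that every $u\in U_{4m}$ has a neighbour $u'\in\mathcal N_m$ with
\[
\|u'u^{-1}-1\|\leq1/m\qquad\text{and}\qquad\|uu'^{-1}-1\|\leq1/m .
\]
As the norms are polynomially bounded on $U_{4m}$, we can take $\#\mathcal N_m$ polynomial in $m$. Fix $m_0\geq\max(m_*,8)$ so large that, with $m_j=2^jm_0$,
\[
\sum_{j\geq0}\#\mathcal N_{m_j}\,e^{-cm_j}\leq\delta .
\]
For $n<2m_0$ the level, $u_n$ and $g_n$ are bounded, so the event to be estimated is empty if $K'$ is large.

Otherwise choose $J\geq1$ with $m_J\leq n<2m_J$. Set $t_J=0$ and $t_j=n-m_j$ for $0\leq j<J$, so that $m_j\leq t_j-t_{j+1}\leq3m_j$. Set
\[
v_j=y_n\cdots y_{t_j+1},\qquad z_j=g_{t_j}z,\qquad \theta_J=1,\qquad\theta_j=(1-1/m_j)^2\,\theta_{j+1}.
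\]
Then $v_{j+1}\in U_{4m_j}$, and $\theta_0\geq1-4/m_0\geq1/2$.

Condition on the first $t_{j+1}$ steps. Apply Lemma \ref{stage} to the next $t_j-t_{j+1}$ steps, with $m=m_j$ and $\theta=(1-1/m_j)\theta_{j+1}$, for each $u'\in\mathcal N_{m_j}$ such that $(u',z_{j+1})$ is $(2\eta m_j,\theta)$-safe. Outside an event of probability at most $\delta$, its conclusion holds for all these $j$ and $u'$.

Place ourselves outside this event, and suppose that $(v_{j+1},z_{j+1})$ is $(\eta m_{j+1},\theta_{j+1})$-safe. Let $u'$ be a neighbour of $v_{j+1}$, and let $p=y_{t_j}\cdots y_{t_{j+1}+1}$. Then $(u',z_{j+1})$ is $(2\eta m_j,\theta)$-safe, so $(u'p^{-1},z_j)$ is $(\eta m_j,\theta)$-safe. Since $v_j=(v_{j+1}u'^{-1})\,u'p^{-1}$, the pair $(v_j,z_j)$ is $(\eta m_j,\theta_j)$-safe.

Now $(v_J,z_J)=(u_n,z)$ and $\eta n/2\leq\eta m_J$. So if $(u_n,z)$ is $(\eta n/2,1)$-safe, a descending induction shows that $(v_0,z_0)$ is $(\eta m_0,1/2)$-safe. As $v_0\in U_{m_0}$, the point $z_0\Lambda$ lies in a compact set which depends only on $A$ and $m_0$. The same is true of $g_nz\Lambda$, which is $m_0$ bounded steps further.
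\end{proof}

\subsection{The unipotent component}

The group $U$ acts unipotently on the Euclidean space $\mathcal E$, by composition on the left. For $v\in\mathcal E$ we set $\psi_m(v)=(\E|u_mv|^2)^{1/2}$.

We shall use two results on anti-concentration. Let $\xi^{(1)},\dots,\xi^{(m)}$ be independent copies of a fixed bounded centred random vector with identity covariance. Let $f$ be a real polynomial of bounded degree, affine in each $\xi^{(i)}$, with $\E f^2=1$. Its $i$-th \emph{influence} is the mean of its conditional variance given the other variables.

The invariance principle of \cite{MOO} says that, as the largest influence tends to $0$, the L\'evy distance between the law of $f$ and the law of the same polynomial in standard Gaussian vectors tends to $0$, uniformly in $m$ and $f$. The inequality of \cite{CW} says that this Gaussian polynomial lies in $[-\eps,\eps]$ with probability $O(\eps^{1/\deg f})$.

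\begin{lem}\label{moments}
There is $\kappa>0$, and for every $\delta>0$ there is $\eps>0$, such that for all $v\neq0$ and $m\geq0$:
\begin{enumerate}[i)]
\item $\psi_m(yv)\geq\kappa\,\psi_{m+1}(v)$ for every $y$ in the support of $y_1$;
\item $\Prob\big(|u_mv|\leq\eps\,\psi_m(v)\big)\leq\delta$;
\item if $I$ is a finite interval of $\Z_{\geq0}$ and $I'\subset I$ satisfies $\#I'\geq\delta\,\#I$, then
\[
\max_{k\in I'}\psi_k(v)\geq\eps\max_{k\in I}\psi_k(v);
\]
\item if $\mu$ is centred, $\psi_m(v)\geq\kappa|v|$;
\item if $v$ is not fixed by $U$, then $\psi_k(v)\to\infty$ as $k\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with a remark on interpolation. Let $p$ be a polynomial of degree at most $q$, and let $I'\subset I$ have at least $\max(q+1,\delta\,\#I)$ elements. Then $I'$ contains $q+1$ points at mutual distances at least $\#I'/(2q+2)$, and Lagrange's formula gives
\begin{equation}\label{lagrange}
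\max_I|p|\leq C(q,\delta)\max_{I'}|p| .
\end{equation}

The operator $Q(B)=\E(y_1^{*}By_1)$ on $\mathrm{End}(\mathcal E)$ is unipotent. So $\psi_m(v)^2=\langle Q^m(1)v,v\rangle$ is a polynomial in $m$ of bounded degree. This gives $iii)$ when $\#I'$ exceeds the degree. Otherwise $\#I$ is bounded in terms of $\delta$, and $iii)$ holds because $\psi_{k+1}/\psi_k$ is bounded above and below.

Write $y_i=P+\sum_\alpha\xi^{(i)}_\alpha B_\alpha$, where $P=\E y_1$ and the $\xi^{(i)}_\alpha$ are bounded, centred and orthonormal. In a suitable basis $P-1$ and the $B_\alpha=\E(\xi^{(1)}_\alpha y_1)$ are strictly upper triangular. So $u_mv$ is a polynomial of degree less than $\dim\mathcal E$, affine in each $\xi^{(i)}$. The sum over its coordinates of the $i$-th influences is
\[
\mathcal I_i=\Big\langle Q^{i-1}\Big(\sum_\alpha B_\alpha^{*}\,Q^{m-i}(1)\,B_\alpha\Big)v,\,v\Big\rangle .
\]
This is a polynomial in $i$ of bounded degree. Expanding $u_mv$ in orthonormal monomials shows that $\sum_{i=1}^m\mathcal I_i\leq\dim\mathcal E\cdot\psi_m(v)^2$. Apply \eqref{lagrange} to the set of $i$ where $\mathcal I_i$ is at most twice its average. We get
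\begin{equation}\label{infl}
\mathcal I_i\leq C\,\psi_m(v)^2/m\qquad(1\leq i\leq m),
\end{equation}
the case of bounded $m$ being trivial.

$i)$ Take the influences of $u_{m+1}v$. We have $\psi_{m+1}(v)^2=\psi_m(Pv)^2+\mathcal I_1$ and $\psi_m(yv)\geq\psi_m(Pv)-C\sqrt{\mathcal I_1}$. By \eqref{infl} this gives $i)$ for large $m$. For bounded $m$ all the $\psi_m$ are equivalent to $|\cdot|$.

$ii)$ Some coordinate $f$ of $u_mv$ satisfies $\E f^2\geq\psi_m(v)^2/\dim\mathcal E$. After normalization its influences are $O(1/m)$. The two results recalled above give $\eps$ and $m_1$ such that $ii)$ holds for $m\geq m_1$. For $m<m_1$ the ratio $|u_mv|/\psi_m(v)$ is bounded below, and we decrease $\eps$.

$iv)$ By \eqref{char} and Zariski density, the image of $y_1$ in $U/[U,U]$ is centred with non-degenerate covariance. Choose complements in the lower central series of $\mathrm{Lie}(U)$, and let $\mathsf d_t$ multiply the $j$-th one by $t^j$. The central limit theorem on nilpotent groups \cite{CR} says that $Z_m=\mathsf d_{1/\sqrt m}\log u_m$ converges in law to an absolutely continuous measure.

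Suppose that $\psi_m(v_m)/|v_m|\to0$ along a sequence; then $m\to\infty$. The polynomial maps $F_m(Z)=\exp(\mathsf d_{\sqrt m}Z)\,v_m$ have bounded degree and $F_m(0)=v_m$. Scale $v_m$ so that the largest coefficient of $F_m$ has norm $1$, and extract a limit $F\neq0$. Then $|v_m|\leq1$, so $\E|F_m(Z_m)|^2=\psi_m(v_m)^2\to0$. Hence $F$ vanishes almost everywhere for the limit law, which is absurd.

$v)$ Let $E_0$ be the span of $Uv$, $E_1=\mathrm{Lie}(U)E_0$ and $E_2=\mathrm{Lie}(U)E_1$. Then $E_2\subsetneq E_1$. If a linear form $f$ vanishes on $E_2$ but not on $E_1$, then $\chi(u)=f(uv-v)$ is a non-zero homomorphism $U\to\R$. By \eqref{char}, $\chi(y_1)$ is not almost surely zero. Hence $\E\,\chi(u_k)^2\to\infty$.
\end{proof}

In the next statement $\mathbf u$ denotes either $u_n$ for a fixed $n$, or $u_{\mathbf n}$ where $\mathbf n$ is uniform in $\{0,\dots,2^J-1\}$ and independent of the walk.

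\begin{prop}\label{marking}
For all $\rho,\delta\in(0,1)$ there is $\rho'>0$, independent of $n$ and $J$, with the following property. Let $T\geq0$, $z\in G$ and $v_\Delta=a^T\phi_{1,zw_\Delta}$. If $\E|\mathbf uv_\Delta|^2>\rho^2$ for all $\Delta$, then
\[
\Prob\Big(\inf_{\Delta\in\mathcal L}|\mathbf uv_\Delta|\geq\rho'\Big)\geq1-\delta .
\]
\end{prop}

\begin{proof}
We reveal $\mathbf u$ through a finite filtration $(\mathcal G_k)$, with $\mathcal G_0$ trivial. In the second case we first reveal the binary digits of $\mathbf n$, starting from the highest. Then, in both cases, we reveal $y_1,y_2,\dots$ one at a time. Set $\Psi_k(v)=\E(|\mathbf uv|^2\mid\mathcal G_k)^{1/2}$. We claim that there are $\kappa'>0$ and $\eps=\eps(\delta)\in(0,1)$ such that
\begin{equation}\label{pred}
\Psi_{k+1}(v)\geq\kappa'\,\Psi_k(v),\qquad\Prob\big(\eps\Psi_k(v)\leq|\mathbf uv|\leq\Psi_k(v)/\eps\ \big|\ \mathcal G_k\big)\geq1-\delta/d .
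\end{equation}

The upper bound on $|\mathbf uv|$ is Chebyshev's inequality. Once the number of steps $n$ is known and $i$ steps are revealed, $\Psi_k(v)=\psi_{n-i}(u_iv)$, and the other bounds are $i)$ and $ii)$ of Lemma \ref{moments}. While the digits are being revealed, $\Psi_k(v)^2$ is the mean of $\psi_m(v)^2$ over a dyadic interval $I$. Let $I_1$ be a half of $I$. Apply $iii)$ to the set of $m\in I_1$ where $\psi_m(v)^2$ is at most twice its mean over $I_1$. This gives
\begin{equation}\label{half}
\frac1{\#I_1}\sum_{m\in I_1}\psi_m(v)^2\geq c\max_{m\in I}\psi_m(v)^2 ,
\end{equation}
hence the first bound in \eqref{pred}. By $iii)$ again, $\psi_m(v)\geq\eps\max_{I}\psi_\cdot(v)$ for all $m\in I$ outside a proportion which tends to $0$ with $\eps$. Together with $ii)$ this gives the second bound.

We now mark some elements of $\mathcal L$. At each time $k$, as long as there is an unmarked non-trivial $\Delta$ which is comparable with all the marked elements and satisfies $\Psi_k(v_\Delta)\leq\rho$, we mark the first one in a fixed enumeration. The marked elements form a chain, so there are fewer than $d$ of them, and none is marked at time $0$.

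An element marked at time $k$ was comparable with all the marks at time $k-1$, so it satisfied $\Psi_{k-1}(v_\Delta)>\rho$. Thus $\kappa'\rho\leq\Psi_k(v_\Delta)\leq\rho$. The marking times are stopping times. By \eqref{pred}, with probability at least $1-\delta$ every marked element satisfies $\eps\kappa'\rho\leq|\mathbf uv_\Delta|\leq\rho/\eps$.

Place ourselves on this event and set $l(\Delta)=\log|\mathbf uv_\Delta|$. Let $F_0<\dots<F_s$ be the chain made of the marked and the trivial elements. At the final time $\Psi_k(v)=|\mathbf uv|$. So there is $R=R(\rho,\delta)$ such that $|l(F_i)|\leq R$ for all $i$, and $l\geq-R$ on every element comparable with all the $F_i$.

Let $\Delta$ be arbitrary and set $\Delta_i=\Delta\wedge F_i$. The meet of $\Delta_i$ and $F_{i-1}$ is $\Delta_{i-1}$, and their join lies between $F_{i-1}$ and $F_i$. Since $\mathbf uv_\Delta=a^T\phi_{\mathbf u,zw_\Delta}$, Lemma \ref{norms} $ii)$ gives
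\[
l(\Delta_i)\geq l(\Delta_{i-1})+l(\Delta_i\vee F_{i-1})-l(F_{i-1})-\log C_0\geq l(\Delta_{i-1})-2R-\log C_0 .
\]
As $l(\Delta_0)=0$ and $\Delta_s=\Delta$, we conclude that $l(\Delta)\geq-d(2R+\log C_0)$.
\end{proof}

\section{Recurrence and invariant measures}\label{proofs}

\subsection{Recurrence}

Fix a compact set $K\subset X$. We first describe the starting points.

\begin{lem}\label{start}
There is $\rho_K>0$ such that every $x\in(H\cap G)K$ can be written $z\Lambda$, with a level $T(x)\geq0$ satisfying
\[
\|\phi_{1,zw_\Delta}\|_{T(x)}\geq\rho_K
\]
for all $\Delta$ outside a finite set. For $\Delta$ in this finite set, $zw_\Delta$ is fixed by $D$ but not by $U$. If $x\in K$, we can take $T(x)=0$ and the finite set is empty.
\end{lem}

\begin{proof}
By (H3) there is $\rho>0$ such that $\|z_0w_\Delta\|\geq\rho$ for all $\Delta$ whenever $z_0\Lambda\in K$. Set $\rho_K=\rho/C_0$ and write $z=gz_0$ with $g\in H\cap G$. By Lemma \ref{norms} $i)$, the inequality holds at every level when $\|zw_\Delta\|\geq\rho$. By (H2) there are only finitely many other $\Delta$, and none if $g=1$. For these, $zw_\Delta$ is not fixed by $H$, since it would then be equal to $z_0w_\Delta$. If it is not fixed by $D$, the inequality holds at a large level by Lemma \ref{norms} $iii)$.
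\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $ii)$ take $\mathbf u=u_n$. For $i)$ take $\mathbf u=u_{\mathbf n}$ with $n\leq2^J<2n$; the probability of being outside $K'$ at a uniform time in $\{0,\dots,n-1\}$ is at most twice the one at time $\mathbf n$. In both cases
\[
\E|\mathbf uv|^2\geq c\,|v|^2\qquad\text{for all }v\in\mathcal E,
\]
with $c>0$ independent of $n$. This follows from Lemma \ref{moments} $iv)$ in the centred case, and from \eqref{half} and $\psi_0(v)=|v|$ in the Ces\`aro case.

Take $z$ and $T=T(x)$ as in Lemma \ref{start}, and set $v_\Delta=a^T\phi_{1,zw_\Delta}$. By Lemma \ref{norms} $i)$ there is $\rho\in(0,1)$, which does not depend on $x$, such that $\E|\mathbf uv_\Delta|^2>\rho^2$ outside the finite exceptional set. For exceptional $\Delta$ the vector $v_\Delta$ is not fixed by $U$, so the same bound holds for $n\geq n(x)$ by Lemma \ref{moments} $v)$.

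Let $\rho'$ be given by Proposition \ref{marking}, and choose $A\geq A_0$ with $e^{-A}\leq\rho'/C_0$. With probability at least $1-\delta$ the pair $(\mathbf u,z)$ is $(T,1)$-safe. Let $K'$ be given by Proposition \ref{compare}; it does not depend on $x$. For every time $k\geq2T/\eta$,
\[
\Prob(g_kx\notin K')\leq\delta+\Prob\big((u_k,z)\text{ is not }(T,1)\text{-safe}\big).
\]
If $x\in K$, then $T=0$ and this holds for all $k$. Otherwise finitely many times are excluded, and they are negligible for large $n$. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perfect}]
Here $U$ is trivial, and we always take $u=1$ and $\theta=1$. Fix $M'>\gamma+\E\,\ell(b_1)$ and $\delta_0<\min(1,\gamma/(2M'))$. For $N$ large let $Z\geq-\gamma N$ be a random variable with
\[
\Prob(Z+\gamma N>s)=\min\big(\delta_0,\ \Prob(L_N+\gamma N>s)\big)\qquad(s\geq0).
\]
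Then
\[
\E Z\leq-\gamma N+\delta_0M'N+\E(L_N+\gamma N-M'N)^+,
\]
and the last term is $o(N)$ by the law of large numbers in $L^1$. Fix $N$ such that $\E Z<0$ and Proposition \ref{block} applies. Choose $A\geq A_0$ with $e^{-A}\leq\rho_K$. By Lemma \ref{start}, whose exceptional set is now empty, $(1,z)$ is safe at the level $T_0+T(x)$.

Follow the level along blocks of length $N$. When the event of Proposition \ref{block} $ii)$ occurs, replace $T$ by $\max(T-\gamma N,T_0)$. Otherwise add to $T$ the sum of the $\ell(b_j)$ over the block. Before truncation at $T_0$, the conditional law of each increment is stochastically dominated by the law of $Z$. So, on an enlarged probability space, there are independent copies $Z_i$ of $Z$ such that $(1,g_{iN}z)$ is safe at the level $T_0+V_i$, where
\[
V_0=T(x),\qquad V_i=(V_{i-1}+Z_i)^+ .
\]

Since $\E Z<0$, this recursion has a finite stationary ergodic solution $(V_i^*)$. We have $V_i\leq V_i^*$ for all $i$ if $V_0=0$. For any $V_0$, almost surely $V_i=V_i^*$ for large $i$.

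At the times $iN+k$, $0\leq k<N$, the pair is safe at the level $T_0+V_i+L^{(i)}$ by Proposition \ref{block} $i)$, where $L^{(i)}$ is the sum of the $\ell(b_j)$ over the block in progress. The $L^{(i)}$ are independent with the same law. Choose $R$ such that $\Prob(V_0^*>R)+\Prob(L_N>R)<\delta/2$, and let $K'$ be a compact set containing the points which are safe at the level $T_0+2R$. The bounds on the probabilities follow, and the almost sure bound is given by the ergodic theorem.
\end{proof}

\subsection{Walks with a drift}\label{drift}

We recall Breuillard's example \cite{Br}, in a form which applies to every compactly supported non-centred measure. Choose $\chi$ such that $m=\int\chi(\Ad g)\,d\mu(g)>0$. Let the walk act on $\SL_2(\R)/\SL_2(\Z)$ through the matrices
\[
\begin{pmatrix}1&\chi(\Ad g)\\0&1\end{pmatrix}.
\]
Choose $\alpha\in\R$ such that $0<\eps_q:=p-q\alpha=o(1/q)$ along a sequence of integers $p,q$ with $q\to\infty$. Start from the lattice $\{(q,q\alpha-p):p,q\in\Z\}$.

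At time $n=\lfloor q/(m\eps_q)\rfloor$ the lattice contains the non-zero vector $(q-\eps_q\chi(\Ad g_n),-\eps_q)$. Its $L^2$ norm is $O(\eps_q\sqrt n)=O(\sqrt{q\eps_q})$, which tends to $0$. Along these times all the mass escapes. So conclusion $ii)$ of Theorem \ref{main} fails on this space, and on its product with $X$.

\subsection{Invariant Radon measures}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $H$ be the Zariski closure of $\Ad\,\Gamma$. Choose a finitely generated subgroup of $\Gamma$ whose image has a Zariski closure of maximal dimension. The identity component $H_1$ of this closure is normal in $H$, and the image of $\Gamma$ in $H/H_1$ is locally finite. By Schur's theorem this image is virtually abelian. Since it is Zariski dense and its elements are semisimple, $H/H_1$ is a torus. Being generated by unipotent elements, this torus is trivial. So $\Gamma$ carries a symmetric finitely supported probability $\mu$ whose associated group is $H$.

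Let $\nu$ be a $\Gamma$-invariant ergodic Radon measure, and let $O$ be a relatively compact open set with $\nu(O)>0$. The invariant open set $\Gamma O$ has full measure. Apply Theorem \ref{main} $ii)$ to $K=\overline O$ and $\delta=1/2$. By invariance and Fatou's lemma,
\[
\nu(K')=\liminf_{n\to\infty}\int_X\Prob(g_nx\in K')\,d\nu(x)\geq\tfrac12\,\nu(\Gamma O).
\]
Hence $\nu(X)\leq2\nu(K')<\infty$. The last assertion is the case of the counting measure on an orbit.
\end{proof}

\end{document}
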